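# Sharpness of the uniqueness transition for Boolean models in hyperbolic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary Boolean model in hyperbolic space can have infinitely many unbounded clusters, which merge into one at a threshold $\gamma_u$ of the intensity. For connected particles of bounded diameter in any dimension $d\ge3$, the geometry on both sides of this threshold is determined. Below $\gamma_u$, connections outside a horoball decay exponentially in the horospherical distance. Every unbounded cluster then has a totally disconnected limit set of Hausdorff dimension $d-1-\xi$, where $\xi$ is the decay rate of the connection probabilities. Above $\gamma_u$, the model percolates within a bounded distance of any given horosphere. Thus there is no intermediate phase. The rate $\xi$ is still positive at $\gamma_u$, so that the dimension of the limit sets jumps.

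## 1 Introduction

The Boolean model is the union $Z$ of the particles of a stationary Poisson particle process. Hug, Last and Schulte [10] developed this model in hyperbolic space $\mathbb H^d$ for general particle distributions. They determined the asymptotic behavior of its additive functionals, in which horoballs play a role without Euclidean counterpart. Such functionals do not detect how particles link up over long distances. We study the connected components, or *clusters*, of $Z$ and find that horoballs govern their geometry as well.

Euclidean percolation has one phase transition, which is sharp in two senses. Below it, clusters have exponential tails. Above it, for $d\ge3$, percolation already takes place in a slab [9]. In $\mathbb H^d$ there is a second transition, at the *uniqueness threshold*
$$\gamma_u:=\inf\{\gamma>0:\ \text{at intensity }\gamma,\ Z\text{ has almost surely exactly one unbounded cluster}\}.$$
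In the plane this transition can be analyzed by duality [1, 14, 15, 19]. For $d\ge3$ duality is not available, and the ideal boundary has room for many disjoint continua. One could therefore imagine a phase in which infinitely many clusters coexist while each of them spreads along the ideal boundary. We show that there is no such phase. Our main findings are the following.

- *Sharpness.* For $\gamma<\gamma_u$, the clusters in the complement of a horoball have exponential tails in the horospherical distance. For $\gamma>\gamma_u$, there is an unbounded cluster between two concentric horospheres (Theorem 3.1).
- *Decay of connections.* Connection probabilities decay exponentially, at a rate that stays positive up to and including $\gamma_u$. For $\gamma>\gamma_u$ they are bounded away from zero (Theorem 3.2).
- *Limit sets.* Below $\gamma_u$, limit sets are totally disconnected, and we compute their dimension. As $\gamma\uparrow\gamma_u$, it tends to a value in $[(d-1)/2,\,d-1)$, and it then jumps to $d-1$ (Theorem 4.1 and Corollary 4.2).

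For Bernoulli percolation on planar hyperbolic tessellations, Lalley [14, 15] described the limit sets and showed that their dimension tends continuously to $1$ at the uniqueness threshold. For discs in $\mathbb H^2$, Tykesson [19] proved uniqueness at $\gamma_u$. In higher dimensions, non-uniqueness phases were found for large balls [19], for rescaled random connection models [5], for hyperbolic graphs [11], and recently for all nonamenable quasi-transitive graphs [18]. The first transition of the continuum model is studied in [6]. These results do not describe the clusters up to the uniqueness threshold.

Two works are closest to ours. Czajkowski [4] used complements of horoballs to show that, on graphs in $\mathbb H^d$, ends of clusters have one-point boundaries below an auxiliary threshold, which he did not identify with the uniqueness threshold. Hutchcroft and Pan [13] proved a dimension jump for products of trees with amenable Cayley graphs and for lamplighter graphs on trees.

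Our proofs use several known ideas. Lemma 7.1 adapts the Burton–Keane argument [3] in the relative form of Hutchcroft and Pan [12], who also studied relative sharpness. Lemma 7.2 is a Poisson version of a comparison due to Vanneuville [20]. Lemma 5.1 is a gluing argument in the spirit of [7], and Lemma 7.5 uses barriers as in [8]. The upper bound in Theorem 3.2 follows the operator argument of [11]. The main new steps are Lemma 6.1, which shows that a long cluster cannot stay far below a horosphere if connections decay slowly, and Lemma 7.3, which passes from the number of particles of a cluster near a horosphere to their spatial extent.

Section 2 introduces the model, and Sections 3 and 4 state the results. Section 5 contains auxiliary results. The proofs are given in Sections 6–8.

## 2 Boolean models and their clusters

### 2.1 Basic facts from hyperbolic geometry

Throughout, $d\ge3$ and $n:=d-1$. We use the half-space model $\mathbb H^d=\mathbb R^n\times(0,\infty)$ and call $y$ the *height* of $z=(x,y)$. The volume element is $y^{-n-1}dx\,dy$, and
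$$\cosh d_h(z,z')=1+\frac{|z-z'|^2}{2yy'}.\tag{2.1}$$
The symbols $|\cdot|$, $\operatorname{dist}$ and $\operatorname{diam}$ are Euclidean, whereas boundedness of subsets of $\mathbb H^d$ refers to $d_h$. The closed hyperbolic ball $\mathbb B(z,r)$ lies between the heights $e^{-r}y$ and $e^ry$ and has Euclidean diameter at most $e^ry$.

Horizontal translations, horizontal rotations and dilations are isometries. In particular, $\sigma_z(w):=(x,0)+yw$ is an isometry which maps $\mathsf p:=(0,1)$ to $z$. The set $\{y\ge1\}$ is a horoball, and $|x-x'|$ is the intrinsic distance on its boundary. For $a\in\mathbb R^n$ and $s>0$ we put
$$H(a,s):=\{z\in\mathbb H^d:|z-(a,0)|<s\},\qquad H_s:=H(0,s).$$
The *limit set* $\partial_\infty A$ of $A\subset\mathbb H^d$ is the set of its accumulation points in $\mathbb R^n\cup\{\infty\}$.

### 2.2 Boolean models

Fix $D\ge1$ and put $\kappa:=e^D$. A *particle* is a nonempty compact connected set of hyperbolic diameter at most $D$. Let $\Lambda$ be a locally finite, isometry invariant measure on the space of particles which gives positive mass to the particles with interior points. In the terminology of [10], the typical particle is connected, has bounded diameter, and has interior points with positive probability. Convexity is not needed. By a covering argument,
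$$\Lambda(\{K:K\cap A\ne\varnothing\})\le C\,V_d(\{z:d_h(z,A)\le1\}),\tag{2.2}$$
where $V_d$ denotes volume. Constants $c,C\in(0,\infty)$ may depend on $d,\Lambda,\gamma$ and on parameters fixed earlier.

Under $\mathbf P=\mathbf P_\gamma$, let $\eta$ be a Poisson process with intensity measure $\gamma\Lambda$, and let $Z:=\bigcup_{K\in\eta}K$. A *path* is a sequence of particles of $\eta$ in which consecutive members intersect. A *cluster in* $W\subset\mathbb H^d$ is a component of the union of the particles of $\eta$ contained in $W$. For compact $A$, let $\mathcal C_W(A)$ be the union of $A$ and all clusters in $W$ that meet $A$. We omit $W$ if $W=\mathbb H^d$.

We use the Mecke formula and the Harris inequality, by which increasing functions of $\eta$ are positively correlated [16, Chapters 4 and 20]. The process $\eta$ is mixing under horizontal translations and under dilations. We also use the following consequence of [17] and the Peierls argument.

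**(P)** In a site percolation on $\mathbb Z^2$ with a given range of dependence and with marginals sufficiently close to one, there is an infinite open component, and any two sites are connected with probability at least $1/2$.

*Filling a ball.* For some $\rho>0$, the particles containing a given ball of radius $\rho$ have positive $\Lambda$-measure. Given $r>0$, cover $\mathbb B(\mathsf p,r)$ by finitely many balls $B_i$ of radius $\rho$ with centers in $\mathbb B(\mathsf p,r)$. Let $\mathcal G_i(z)$ be the class of particles containing $\sigma_zB_i$. These particles meet $\mathbb B(z,r)$ and lie in $\mathbb B(z,r+D)$. Let $F_z$ be the event that $\eta$ has a particle in every $\mathcal G_i(z)$. On $F_z$ we have $\mathbb B(z,r)\subset Z$.

To *fill* $\mathbb B(z,r)$, go through the classes in turn and, whenever one is empty, add a particle drawn from the normalized restriction of $\Lambda$ to it. Denote the result by $\eta^z$. By the Mecke formula, each step multiplies probabilities by at most $1+1/(\gamma\Lambda(\mathcal G_i(z)))$. Hence
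$$\mathbf P(\eta^z\in\cdot\,)\le C_r\,\mathbf P(\eta\in\cdot\,).\tag{2.3}$$
By ergodicity and (2.3), the number of unbounded clusters is almost surely a constant in $\{0,1,\infty\}$.

### 2.3 The decay rate

Let $\tau(t)=\tau_\gamma(t)$ be the probability that two given points at hyperbolic distance $t$ lie in the same cluster. It is bounded away from zero on bounded intervals, and $\tau(s+t)\ge\tau(s)\tau(t)$ by the Harris inequality. Fekete's lemma gives
$$\xi=\xi(\gamma):=\lim_{t\to\infty}-\frac{\log\tau(t)}t=\inf_{t>0}-\frac{\log\tau(t)}t.$$
Thus $\tau(t)\le e^{-\xi t}$. The map $\gamma\mapsto\tau_\gamma(t)$ is nondecreasing and is an increasing limit of continuous functions. Hence $\xi$ is nonincreasing and upper semicontinuous, and therefore left-continuous.

For compact sets $A,A'$ let $g(A,A'):=\mathbf P(\mathcal C(A)\cap A'\ne\varnothing)$. Suppose their hyperbolic diameters are at most $r$. Covering both sets and using the Harris inequality, we get
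$$g(A,A')\le C_r\,e^{-\xi d_h(z,z')},\qquad z\in A,\ z'\in A'.\tag{2.4}$$
Given particles $K_0,\dots,K_k$, the probability that each $K_{i-1}$ is joined to $K_i$, by possibly empty paths without common particles, is at most $\prod_ig(K_{i-1},K_i)$. This is the BK inequality for Poisson processes [2].

## 3 Sharpness and decay of connections

Our main result identifies $\gamma_u$ as the threshold of a sharp transition along horospheres.

**Theorem 3.1.**

(a) *If $\gamma<\gamma_u$, then there are $c,C\in(0,\infty)$ such that, for all $R>0$,*
$$\mathbf P\big(\text{some cluster }\mathcal C\text{ in }\{y\le1\}\text{ meets }\{|x|\le1\}\text{ and has }\operatorname{diam}\mathcal C\ge R\big)\le Ce^{-cR}.\tag{3.1}$$
*For $d=3$ this also holds at $\gamma=\gamma_u$.*

(b) *If $\gamma>\gamma_u$, then for some $T<\infty$ there is almost surely an unbounded cluster in $\{1<y<T\}$.*

In particular, $\gamma_u$ is the limit, as $T\to\infty$, of the critical intensities of the slabs $\{1<y<T\}$.

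**Theorem 3.2.** *We have $0<\gamma_u<\infty$, and the following are equivalent.*

(i) *$Z$ has almost surely exactly one unbounded cluster.*

(ii) $\inf_t\tau_\gamma(t)>0$.

(iii) $\xi(\gamma)=0$.

(iv) $\gamma>\gamma_u$.

*Moreover, $0<\xi(\gamma_u)\le(d-1)/2$.*

## 4 Limit sets

**Theorem 4.1.** *If $\gamma<\gamma_u$, then the following hold almost surely.*

(a) *Every infinite path without repetitions converges to a point of the ideal boundary.*

(b) *The limit set of every unbounded cluster has Hausdorff dimension $d-1-\xi(\gamma)$.*

(c) *The limit set of every cluster is totally disconnected.*

*For $d=3$, (a) and (b) also hold at $\gamma_u$. If $\gamma>\gamma_u$, the limit set of the unbounded cluster is the whole ideal boundary.*

**Corollary 4.2.** *For some $\varepsilon>0$ and every $\gamma\in(\gamma_u-\varepsilon,\gamma_u]$, there are almost surely infinitely many unbounded clusters. As $\gamma\uparrow\gamma_u$, the dimension of their limit sets tends to*
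$$d-1-\xi(\gamma_u)\in\big[\tfrac{d-1}2,\ d-1\big).$$

**Remark 4.3.** For $d\ge4$, our proof gives (3.1) at $\gamma_u$ unless $1\le\xi(\gamma_u)\le(d-2)/2$. We do not settle this remaining case, and we do not prove Theorem 4.1 (c) at $\gamma_u$ itself.

## 5 Auxiliary results

### 5.1 Connections in tubes

Fix $\alpha>\xi$ and choose $t>0$ with $\tau(t)>e^{-\alpha t}$. Put $\theta:=e^{-t}$. Let $E_k(x)$ be the event that $(x,\theta^k)$ and $(x,\theta^{k+1})$ lie in the same cluster in $\mathbb B((x,\theta^k),M)$. We fix $M$ so large that $\mathbf P(E_k(x))\ge\theta^\alpha$. By the Harris inequality,
$$I_m(x):=\bigcap_{k=0}^mE_k(x)\quad\text{satisfies}\quad\mathbf P(I_m(x))\ge\theta^{\alpha(m+1)}.\tag{5.1}$$
For $z=(x,\theta^m)$, let $T_z$ be the closed hyperbolic $M$-neighborhood of the segment from $z$ to $(x,1)$. The event $I_m(x)$ is determined by the particles in $T_z$. It implies that $z$ and $(x,1)$ lie in the same cluster in $T_z$.

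### 5.2 Gluing

**Lemma 5.1.** *Let $A$ be compact, and let $\mathcal Z$ be a countable set of points $z$ with $\mathbb B(z,r+D)\subset W$. Let $L_z$, $z\in\mathcal Z$, be events such that $\eta\in L_z$ implies $\eta^z\in L_z$. Suppose that $\mathcal Z$ splits into $k$ groups such that, for distinct $z,z'$ in one group, the balls $\mathbb B(z,r+D)$ and $\mathbb B(z',r+D)$ are disjoint and $L_{z'}$ does not depend on the particles in $\mathbb B(z,r+D)$. Put*
$$J_z:=\{\mathcal C_W(A)\cap\mathbb B(z,r)\ne\varnothing\},\qquad S:=\bigcup_{z\in\mathcal Z}(L_z\cap F_z\cap J_z).$$
*Then*
$$\sum_{z\in\mathcal Z}\mathbf P\big((L_z\cap J_z)\setminus S\big)\le kC_r\,\mathbf P(S).$$

*Proof.* Let $\eta_z^-$ be $\eta$ with all particles of the classes $\mathcal G_i(z)$ removed. Let $S_z$ be the event that $\eta\in L_z\cap F_z\cap J_z$ and that $\eta_z^-\notin L_{z'}\cap F_{z'}\cap J_{z'}$ for all other $z'$ in the group of $z$.

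For such $z'$, the removal does not affect $L_{z'}\cap F_{z'}$, and $J_{z'}$ is increasing. Since $(\eta^z)^-_z=\eta^-_z$, it follows that $\eta\in(L_z\cap J_z)\setminus S$ implies $\eta^z\in S_z$. By (2.3), the sum is at most $C_r\sum_z\mathbf P(S_z)$. As $S_z\subset S$, it remains to show that the events $S_z$ of one group are disjoint.

Suppose that $\eta\in S_z\cap S_{z'}$ with $z\ne z'$. The union $\Phi_z$ of the particles of $\eta$ in the classes $\mathcal G_i(z)$ is connected and contains $\mathbb B(z,r)$, and likewise for $z'$. Take a shortest, possibly empty, path in $W$ from $A$ to $\Phi_z\cup\Phi_{z'}$. It uses no particle of these classes. By symmetry we may assume that it reaches $\Phi_{z'}$. Then $\eta^-_z\in L_{z'}\cap F_{z'}\cap J_{z'}$, a contradiction. ∎

For a single event $L$, we write $L_z:=\{\sigma_z^{-1}\eta\in L\}$.

**Lemma 5.2.** *Let $r\ge\sqrt n$. Let $L$ be an event that is determined by the particles in some $H_b$ and is preserved by filling $\mathbb B(\mathsf p,r)$. Suppose that $L$ contains an event $G$ of positive probability which is determined by the particles in $\{y<1\}$. Then almost surely every unbounded cluster contains a point $z$ for which $L_z\cap F_z$ occurs.*

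*Proof.* Only countably many ideal points are the sole limit point of a cluster. By isotropy and Fubini's theorem, $\infty$ is almost surely not among them. So every unbounded cluster reaches arbitrarily small heights.

Fix a particle $A$, and let $U$ be the event that $\mathcal C(A)$ reaches arbitrarily small heights. Put $\mathcal Z_m:=2^{-m}(\mathbb Z^n\times\{1\})$ and $S_m:=\bigcup_{z\in\mathcal Z_m}(L_z\cap F_z\cap J_z)$, with $W=\mathbb H^d$. By the Mecke formula, it suffices to show that $S_\infty:=\limsup_mS_m$ occurs almost surely on $U$.

Let $E$ be an event determined by the particles in a bounded set, and let $m$ be large. On $U$, some ball $\mathbb B(z,r)$, $z\in\mathcal Z_m$, is joined to $A$ by particles that meet $\{y\ge2^{-m}\}$. Let $z^*$ be the first such $z$ in a fixed enumeration. The event $E\cap\{z^*=z\}$ is independent of $G_z$. We apply Lemma 5.1 to the events $E\cap L_z$, with residue classes modulo a large integer as groups. This gives
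$$\mathbf P(G)\,\mathbf P(E\cap U)\le\mathbf P\Big(\bigcup_{z\in\mathcal Z_m}(E\cap L_z\cap J_z)\Big)\le C\,\mathbf P(E\cap S_m),$$
where $C$ does not depend on $E$ or $m$. Hence $\mathbf P(G)\mathbf P(E\cap U)\le C\mathbf P(E\cap S_\infty)$. By approximation this holds for all events $E$, and we take $E=S_\infty^c$. ∎

### 5.3 Crossings near the ideal boundary

For $s\in(0,1)$, let $D_{s,\varepsilon}$ be the event that a path in $\{y<\varepsilon\}$ leads from $H_s$ to $H_1^c$. The event $D_s:=\bigcap_{\varepsilon>0}D_{s,\varepsilon}$ is a tail event, so it has probability zero or one.

**Lemma 5.3.** *If $\mathbf P(D_s)=0$ for some $s$, then (3.1) holds and $\xi>0$.*

*Proof.* We have $\mathbf P(D_{s,\varepsilon})\to0$ as $\varepsilon\to0$. For small $\varepsilon$, this event is determined by the particles in $H_2$.

Tile $\mathbb R^n$ by cubes of diameter $sR_0$. Call a cube with center $a$ *bad* if a path in $\{y\le1\}$ leads from $H(a,sR_0)$ to $H(a,R_0)^c$. As $R_0\to\infty$, the probability of being bad tends to zero, while the range of dependence, measured in cubes, stays bounded. For large $R_0$, a cluster in $\{y\le1\}$ of diameter greater than $2R_0$ projects into a connected set of bad cubes. Counting paths of bad cubes gives (3.1).

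Next fix a small $\varepsilon$. By the Harris inequality, with positive probability $D_{s,\kappa\varepsilon}$ fails and no particle meets $H_1\cap\{y\ge\varepsilon\}$. In that case no path leads from $H_s$ to $H_1^c$. The absence of such a path depends only on the particles meeting the closed shell between these sets. Its dilates by the powers of a large number are therefore independent. A path from $\mathsf p$ to $(0,e^t)$ crosses at least $ct-C$ of the dilated shells, so $\xi>0$. ∎

## 6 Proofs of the results for the uniqueness phase

The threshold $1$ in the next lemma is the dimension of a curve. A long cluster can be reached from above at so many places that, by Lemma 5.1, it is unlikely to avoid all connections at these places.

**Lemma 6.1.** *Suppose that $\xi<1$. For a particle $A$, let $\rho(x)$ be the distance of $x$ from the projection of $A$ to $\mathbb R^n$. Then, for all $h,R>0$ and $W=\{\rho<R\}$,*
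$$\mathbf P\big(\mathcal C_W(A)\text{ lies in }\{y<h\}\text{ and meets }\{\rho\ge R/2\}\big)\le Ce^{-cR/h},$$
*where $c,C$ do not depend on $A,h,R$.*

*Proof.* Fix $\alpha\in(\xi,1)$, and take $t,\theta,M$ from Section 5.1. Put
$$M':=M+\sqrt n,\qquad r:=M'+t+\sqrt n,\qquad\beta:=e^{r+D}.$$
After a dilation we may assume that $h=e^{-M'}$. Let $w>6\beta$, and for $i\ge1$ define
$$W_i:=\{\rho<iw\},\qquad\mathcal C_i:=\mathcal C_{W_i}(A),\qquad U_i:=\{\mathcal C_i\text{ lies in }\{y<h\}\text{ and meets }\{\rho\ge iw-\beta\}\}.$$
Particles meeting $\{y\le1\}$ have diameter at most $\beta$. By stopping a path just before it leaves $W_i$, we see that $U_{i+1}\subset U_i$, and that the event in the lemma implies $U_i$ if $iw\le R/2$. So it suffices to find $w$ such that $\mathbf P(U_{i+1})\le\mathbf P(U_i)/2$.

For $m\ge0$ let
$$\mathcal Z_m:=\{(x,\theta^m):x\in\theta^m\mathbb Z^n,\ iw+2\beta\le\rho(x)\le(i+1)w-2\beta\}.$$
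For $z\in\mathcal Z_m$, both $T_z$ and $\mathbb B(z,r+D)$ lie in $W_{i+1}\setminus W_i$. Call $z$ *visible* if $\mathcal C_{i+1}$ meets $\mathbb B(z,r)$ but not $T_z$. Let $N_m$ be the number of visible points of $\mathcal Z_m$. We claim that
$$w-6\beta\le2\sqrt n\sum_{m\ge0}\theta^mN_m\qquad\text{on }U_{i+1}.\tag{6.1}$$

Since $\mathcal C_{i+1}$ is connected, every $v\in[iw+3\beta,(i+1)w-3\beta]$ equals $\rho(u)$ for some $(u,y)\in\mathcal C_{i+1}$. The point $(u,1)$ has hyperbolic distance greater than $M'$ from $\mathcal C_{i+1}$. Let $m\ge0$ be maximal such that the segment $\{u\}\times[\theta^m,1]$ has this property. Choose $x\in\theta^m\mathbb Z^n$ with $|x-u|\le\sqrt n\,\theta^m$. Then $z=(x,\theta^m)$ belongs to $\mathcal Z_m$, and $T_z$ misses $\mathcal C_{i+1}$. By the maximality of $m$, we have $d_h(z,\mathcal C_{i+1})\le r$. So $z$ is visible and $|\rho(x)-v|\le\sqrt n\,\theta^m$. This proves (6.1).

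The event $U_{i+1}\cap\{z\text{ is visible}\}$ is unchanged if particles contained in $T_z$ are added or removed. Hence it is independent of $I_m(x)$. We apply Lemma 5.1 to $\mathcal Z_m$, $W_{i+1}$ and $L_z:=U_i\cap I_m(x)$. The groups are residue classes modulo a large integer, so their number does not depend on $A,i,m,w$. On the event $S$ of that lemma, $U_i$ holds and $\mathcal C_{i+1}$ reaches height $1$. Thus $S\subset U_i\setminus U_{i+1}$, and (5.1) gives
$$\theta^{\alpha(m+1)}\,\mathbf E[N_m\mathbf 1_{U_{i+1}}]\le\sum_{z\in\mathcal Z_m}\mathbf P\big((L_z\cap J_z)\setminus S\big)\le C\,\mathbf P(U_i).$$
Together with (6.1), this yields
$$(w-6\beta)\,\mathbf P(U_{i+1})\le C\sum_{m\ge0}\theta^{(1-\alpha)m}\,\mathbf P(U_i).$$
The series converges, so any sufficiently large $w$ will do. ∎

Let $G_h$ be the event that no cluster in $H_1$ which lies in $\{y<h\}$ meets both $H_{1/4}$ and $H_{3/4}^c$.

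**Lemma 6.2.** *If $\xi<1$, then $\mathbf P(G_h)\to1$ as $h\to0$.*

*Proof.* Put $\rho_m:=(1+2^{-m/2})/4$, $R_m:=(\rho_{m-1}-\rho_m)/2$ and $h_m:=2^{1-m}h$. Let $h$ be so small that $\kappa h<1/8$ and $\kappa h_m\le R_m/2$ for all $m\ge1$.

Suppose that a cluster $\mathcal C$ violates $G_h$. Let $m\ge1$ be minimal such that $\mathcal C$ has a point with $|x|\le\rho_m$ and $y\ge h_m/2$. Let $A$ be a particle of $\mathcal C$ containing this point. By minimality, $\mathcal C\cap\{|x|\le\rho_{m-1}\}$ lies in $\{y<h_m\}$.

Define $W$ as in Lemma 6.1 with $R=R_m$. Then $W\subset\{|x|\le\rho_{m-1}\}$. A particle in $W$ that meets $\mathcal C$ lies in $H_1$, and so it belongs to $\mathcal C$. Hence $\mathcal C_W(A)\subset\{y<h_m\}$. The cluster $\mathcal C$ leaves $W$, and the first particle of a path from $A$ which does so has diameter at most $\kappa h_m$. Hence $\mathcal C_W(A)$ meets $\{\rho\ge R_m/2\}$.

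The particle $A$ meets $\{|x|\le1/2,\ h_m/2\le y\le h_m\}$. The Mecke formula, (2.2) and Lemma 6.1 therefore give
$$\mathbf P(G_h^c)\le C\sum_{m\ge1}(2^m/h)^n\exp(-c\,2^{m/2}/h),$$
which tends to zero with $h$. ∎

**Proposition 6.3.** *Suppose that $\xi(\gamma)<1$ and $\mathbf P_\gamma(D_s)=1$ for all $s$. Then almost surely there is exactly one unbounded cluster, and its limit set is the whole ideal boundary. Moreover, there is $\gamma'<\gamma$ with $\xi(\gamma')=0$ at which some slab $\{1<y<T\}$ almost surely contains an unbounded cluster.*

*Proof.* *Step 1: paths with prescribed ends.* We show that almost surely, for all distinct $a,a'\in\mathbb R^n$ and all $s>0$,
$$\text{a path in }H(a,|a-a'|+s)\text{ leads from }H(a,s)\text{ to }H(a',s).\tag{6.2}$$
It suffices to treat fixed data, and we may take $a=0$, $|a'|=1$ and $s<1$. For a unit vector $v$, let $D(v)$ be the event that such a path with $a'=v$ exists in $\{y<\varepsilon\}$ for every $\varepsilon>0$. Its probability is zero or one and does not depend on $v$. Stopping paths when they first leave $H_1$ shows that $D_s$ is covered by the events $D(v)$ with $v$ in a finite $s/2$-net of the unit sphere. Hence $\mathbf P(D(v))=1$.

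*Step 2: gates.* Fix $h<1/(8\kappa)$ with $\mathbf P(G_h)>0$. Choose $r\ge\sqrt n$ and $b\ge1$ such that
$$H_1\cap\{y\ge h\}\subset\mathbb B(\mathsf p,r),\qquad\mathbb B(\mathsf p,r+D)\subset H_b.$$
Let $L$ be the event that every cluster in $H_b$ which meets $H_{1/4}$ and $H_{3/4}^c$ also meets $\mathbb B(\mathsf p,r)$.

A particle that meets $H_{3/4}$ but not $\mathbb B(\mathsf p,r)$ lies in $H_1\cap\{y<h\}$. Hence $G_h\subset L$, and all particles meeting $H_{3/4}$ lie in $H_b$. Filling $\mathbb B(\mathsf p,r)$ preserves $L$, because every cluster changed by the filling meets this ball. So $\mathbf P(L\cap F_{\mathsf p})>0$ by (2.3).

Call $z=(a,s)$ a *gate* if $L_z\cap F_z$ occurs. At a gate,
$$\text{every path from }H(a,s/4)\text{ to }H(a,s)^c\text{ starts in the cluster of }z\text{ in }H(a,bs).\tag{6.3}$$

*Step 3: uniqueness.* By (6.2) and (6.3), two gates $(a,s)$ and $(a',s')$ lie in the same cluster if $H(a,s)$ and $H(a',s')$ are disjoint. By ergodicity there are gates $(a,1)$ with $|a|$ arbitrarily large. So all gates lie in one unbounded cluster. By Lemma 5.2, every unbounded cluster contains a gate, which proves uniqueness. Ergodicity under dilations gives gates $(a,2^{-k})$ with arbitrarily large $k$ for every rational $a$. This identifies the limit set.

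*Step 4: renormalization.* Let $\delta>0$. By ergodicity, there is $s>0$ such that, with probability at least $1-\delta$, some point $(0,2^{-k})$ with $4s\le2^{-k}\le1/(2b)$ is a gate. Since $n\ge2$, we may regard $\mathbb Z^2$ as a subset of $\mathbb R^n$. Call $v\in\mathbb Z^2$ *good* if the following two conditions hold.

- For each neighbor $v'$ of $v$, a path in $H(v,2)\cap\{y>\varepsilon\}$ leads from $H(v,s)$ to $H(v',s)$.
- All paths in $H(v,3)\cap\{y>\varepsilon\}$ from $H(v,s)$ to $H(v,1/2)^c$ lie in one cluster in $H(v,3)\cap\{y>\varepsilon'\}$.

By (6.2), we can choose $\varepsilon$ such that the first condition has probability at least $1-\delta$. Only finitely many particles lie in $H(v,3)\cap\{y>\varepsilon\}$. So by (6.3), we can then choose $\varepsilon'\in(0,\varepsilon)$ such that the second condition has probability at least $1-2\delta$.

Being good is determined by the particles in the bounded set $H(v,3)\cap\{y>\varepsilon'\}$. Its probability is therefore continuous in $\gamma$ and is at least $1-4\delta$ at some $\gamma'<\gamma$. The range of dependence is at most $6$, so (P) applies at $\gamma'$ if $\delta$ is small.

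If $v$ and $v'$ are good neighbors, the path from the first condition at $v$ qualifies for the second condition at both sites. Connected sets of good sites thus give clusters in $\{\varepsilon'<y<3\}$, one of which is unbounded. A dilation gives a slab of the stated form. Finally, for every $v\in\mathbb Z^2$, the congruent bounded sets $H(0,3)\cap\{y>\varepsilon\}$ and $H(v,3)\cap\{y>\varepsilon\}$ are joined with probability at least $1/2$. By (2.4), $\xi(\gamma')=0$. ∎

*Proof of Theorem 3.2 and Theorem 3.1 (b).* Under (i), the Harris inequality gives $\tau(t)\ge\mathbf P(\mathsf p\text{ lies in an unbounded cluster})^2$, which is positive by (2.3). So (i) implies (ii), and (ii) clearly implies (iii).

Under (iii), Lemma 5.3 shows that $\mathbf P(D_s)=1$ for all $s$. Proposition 6.3 then gives (i) and percolation in a slab. It also shows that the set $\{\gamma:\xi(\gamma)=0\}$ has no smallest element. As $\xi$ is nonincreasing, this set equals $(\gamma_u,\infty)$.

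For small $\gamma$, all clusters are bounded, by comparison with a branching process. For large $\gamma$, (P) applies to the events $F_{(v,1)}$, $v\in\mathbb Z^2$, with $r=1$, and gives $\xi=0$. Hence $0<\gamma_u<\infty$ and $\xi(\gamma_u)>0$.

It remains to show that $\xi(\gamma)>n/2$ implies $\gamma<\gamma_u$. Let $y(K)$ be the maximal height of $K$, and put $w(K):=y(K)^{n/2}$. By (2.1), (2.2), (2.4) and invariance,
$$\int g(K,K')\,w(K')\,\Lambda(dK')\le Cw(K)\iint\Big(\frac y{1+|x|^2+y^2}\Big)^{\xi}y^{-n/2-1}\,dx\,dy=C'w(K),$$
where the double integral is finite because $\xi>n/2$.

Add to $\eta$ an independent Poisson process with intensity measure $\varepsilon\Lambda$, and cut paths without repetitions at the new particles. By the Mecke formula and the BK inequality, the expected total weight of the particles joined to a fixed particle $A$ is at most
$$(\gamma+\varepsilon)\,C'\sum_{k\ge0}(\varepsilon C')^k\,w(A).$$
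This is finite for small $\varepsilon$. Under (ii) it would be infinite, so $\gamma+\varepsilon\le\gamma_u$. ∎

## 7 Proof of sharpness below the threshold

For $j\in\mathbb Z$ define the *layer*
$$\mathcal L_j:=\{K:\kappa^{-j-1}<y(K)\le\kappa^{-j}\},$$
and put $O_j:=\{y\le\kappa^{-j}\}$. Intersecting particles belong to equal or consecutive layers. The particles contained in $O_j$ are those of the layers with index at least $j$.

**Lemma 7.1.** *If $\xi>0$, then almost surely every cluster has finitely many particles in each layer and is bounded above in height.*

*Proof.* By dilation invariance, it suffices to consider $\mathcal L_0$ and clusters with a particle in $\mathcal L_0$. Call a family of particles *wide* if it has infinitely many members in $\mathcal L_0$. By ergodicity under translations and by (2.3), the number of wide clusters is a constant in $\{0,1,\infty\}$. If it is $1$, the Harris inequality bounds the connection probabilities on $\{y=1\}$ away from zero, contrary to $\xi>0$.

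Suppose that it is $\infty$. Choose $r$ such that three wide clusters meet $\mathbb B(\mathsf p,r)$ with positive probability. Consider a lattice in $\{y=1\}$ so sparse that no particle meets two of the balls $\mathbb B(z,r)$ around its points. Call a lattice point $z$ a *trifurcation* if $F_z$ occurs and if removing the particles that meet $\mathbb B(z,r)$ leaves at least three wide components of the cluster of $z$. By (2.3), this has positive probability.

In the intersection graph of $\eta$, contract the particles meeting $\mathbb B(z,r)$ to a single vertex, for each trifurcation $z$. Let every particle of $\mathcal L_0$ distribute unit mass equally among its nearest trifurcations in this graph, if its component has any. By invariance under the lattice, the expected mass received by a lattice point is finite. A wide branch at $z$ without trifurcations would send infinite mass to $z$. So every wide branch contains a trifurcation.

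We can therefore choose $R$ with the following property. Given that $z$ is a trifurcation, with probability at least $3/4$ three of its branches contain trifurcations within Euclidean distance $R$ of $z$.

Let $Y$ be the set of trifurcations over a large cube. In each component, take a minimal subtree containing its points of $Y$. All leaves of these trees are in $Y$. Every $z\in Y$ with three branches meeting $Y$ has degree at least three. A tree has fewer such vertices than leaves, so they form at most half of $Y$. Taking expectations and letting the cube grow, we obtain $3/4\le1/2$. Thus there are no wide clusters.

Now consider the particles of $\mathcal L_0$ whose cluster has at most $k$ particles in $\mathcal L_0$ and some particle in $\mathcal L_{-m}$. Let each of them distribute unit mass equally among the nearest particles of $\mathcal L_{-m}$ in its cluster. No particle receives more than $k$. By translation invariance and (2.2), the senders have intensity at most $Ck\kappa^{-nm}$ per unit horizontal volume. A cluster of unbounded height with a particle in $\mathcal L_0$ has particles in all $\mathcal L_{-m}$. Letting $m\to\infty$ for each $k$ excludes such clusters. ∎

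For compact $A$, let $N(A)$ be the number of particles of $\eta$ in $\mathcal L_0$ that are joined to $A$ by a path in $O_0$.

**Lemma 7.2.** *If $\gamma<\gamma_u$, there is $\lambda>0$ such that $\mathbf E_\gamma e^{\lambda N(A)}$ is bounded uniformly in $A\in\mathcal L_{-1}\cup\mathcal L_0$.*

*Proof.* Fix $\gamma_1\in(\gamma,\gamma_u)$. Then $\xi(\gamma_1)>0$, so Lemma 7.1 applies at $\gamma_1$.

Under $\mathbf P_{\gamma_1}$, the variables $N(A)$, $A\in\bigcup_{j\ge-1}\mathcal L_j$, are uniformly tight. Indeed, for fixed $j$, all $A\in\mathcal L_j$ lie in horizontal translates of one compact set, and the clusters meeting this set have finitely many particles in $\mathcal L_0$. Moreover, $\sup_{A\in\mathcal L_j}\mathbf P_{\gamma_1}(N(A)\ge1)\to0$ as $j\to\infty$, by dilation invariance and because clusters are bounded above in height. Hence there is $\lambda>0$ such that
$$e^{-\lambda}\,\mathbf E_{\gamma_1}e^{-\lambda N(K)}\ge\gamma/\gamma_1\qquad\text{for all }K\in\bigcup_{j\ge-1}\mathcal L_j.\tag{7.1}$$

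Let $\mathcal V$ be a measurable set of particles in $O_0$. Define $N_{\mathcal V}(A)$ like $N(A)$, using only particles from $\mathcal V$. Define $N^k_{\mathcal V}(A)$ by using, in addition, only paths of at most $k$ particles. We prove by induction on $k$ that, for all $\mathcal V$ and all compact $A$,
$$\mathbf E_\gamma e^{\lambda N^k_{\mathcal V}(A)}\le\big(\mathbf E_{\gamma_1}e^{-\lambda N_{\mathcal V}(A)}\big)^{-1}.\tag{7.2}$$
Letting $k\to\infty$ and using (7.1) then proves the lemma.

The case $k=0$ is trivial. For the induction step, let $\mu$ be the restriction of $\eta$ to the particles of $\mathcal V$ that meet $A$. Let $|\mu|$ be their number and $A_\mu$ their union, and let $\mathcal V'$ consist of the particles of $\mathcal V$ that miss $A$. Then
$$N^{k+1}_{\mathcal V}(A)=\mu(\mathcal L_0)+N^k_{\mathcal V'}(A_\mu),$$
the same identity holds without the superscripts, and $\mu$ is independent of the restriction of $\eta$ to $\mathcal V'$. For a deterministic finite configuration $\mu$, put
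$$f(\mu):=e^{-\lambda\mu(\mathcal L_0)}\,\mathbf E_{\gamma_1}e^{-\lambda N_{\mathcal V'}(A_\mu)}.$$
By the induction hypothesis, it suffices to show that $\mathbf E_\gamma[1/f(\mu)]\,\mathbf E_{\gamma_1}f(\mu)\le1$.

The function $f$ is decreasing and $f(0)=1$. Since $N_{\mathcal V'}(A_\mu\cup K)\le N_{\mathcal V'}(A_\mu)+N(K)$, the Harris inequality and (7.1) give
$$f(\mu+\delta_K)\ge(\gamma/\gamma_1)f(\mu).$$
The law of $\mu$ under $\mathbf P_{\gamma_1}$ has a density $\varphi(\mu)=c\,(\gamma_1/\gamma)^{|\mu|}$ with respect to its law under $\mathbf P_\gamma$. Thus both $1/f$ and $\varphi f$ are increasing. A second application of the Harris inequality yields
$$\mathbf E_\gamma[1/f]\;\mathbf E_{\gamma_1}f=\mathbf E_\gamma[1/f]\;\mathbf E_\gamma[\varphi f]\le\mathbf E_\gamma\varphi=1.\qquad∎$$

Lemma 7.2 does not yet bound distances, because two particles of $\mathcal L_0$ might be joined by a long excursion through lower layers. For $A\in\mathcal L_{j-1}\cup\mathcal L_j$, let $X_j(A)$ be the supremum of $\operatorname{dist}(A,K)$ over the particles $K\in\mathcal L_j$ of $\eta$ that are joined to $A$ in $O_j$, with $\sup\varnothing:=0$. Put
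$$\Psi(R):=\sup\{\mathbf P(X_0(A)>R):A\in\mathcal L_{-1}\cup\mathcal L_0\}.$$

**Lemma 7.3.** *If $\gamma<\gamma_u$, then $\Psi(R)$ decays faster than every power of $R$.*

*Proof.* By Lemma 7.1, $\Psi(R)\to0$ as $R\to\infty$. Define $\Psi_k$ like $\Psi$, using only the particles of $\eta$ in $\mathcal L_0,\dots,\mathcal L_{k-1}$. Then $\Psi_0=0$ and $\Psi=\sup_k\Psi_k$.

We explore the cluster of $A$ in these $k$ layers, starting with a queue that contains only $A$. In step $i$, take the next particle $A_i$ from the queue. Reveal all so far unrevealed particles of $\mathcal L_1,\dots,\mathcal L_{k-1}$ that are joined to $A_i$ through these layers. Then reveal the new particles of $\mathcal L_0$ that meet one of them or $A_i$, and append these to the queue. There are at most $N(A)+1$ steps.

Let $Y_i$ be the largest distance from $A_i$ of a particle of $\mathcal L_1$ revealed in step $i$. Put $Y_i:=0$ if there is no such particle or no such step. Given the past, the unrevealed particles form a Poisson process whose intensity measure is a restriction of $\gamma\Lambda$. Dilation by $\kappa\ge2$ therefore gives
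$$\mathbf P(Y_i>R/2\mid\text{past})\le\Psi_{k-1}(R).$$
All particles involved have diameter at most $\kappa^2$. So every particle of $\mathcal L_0$ that is found lies within distance $\sum_i(Y_i+2\kappa^2)$ of $A$, where the sum runs over the steps taken.

Suppose that there are at most $\ell$ steps and that this sum exceeds $R\ge16\kappa^2\ell$. Then $\sum_iY_i>7R/8$. So either one of the $Y_i$ exceeds $3R/4$, or two of them exceed $R/(8\ell)$. With Lemma 7.2 we obtain
$$\Psi_k(R)\le Ce^{-\lambda\ell}+\ell\,\Psi_{k-1}(3R/2)+\ell^2\,\Psi_{k-1}\big(R/(4\ell)\big)^2,\qquad R\ge16\kappa^2\ell.\tag{7.3}$$

Let $\psi(t):=\exp(-(\log t)^2)$ for $t\ge1$. Since $2\log(3/2)>1/4$ and $2\cdot(3/4)^2>1$, there is $t_0\ge16$ such that
$$Ce^{-\lambda\lfloor t^{1/4}\rfloor}+t^{1/4}\psi(3t/2)+t^{1/2}\psi(t^{3/4}/4)^2\le\psi(t),\qquad t\ge t_0.$$
Choose $R_0\ge16\kappa^2$ with $\Psi(R_0)\le\psi(t_0)$. We claim that $\Psi_k(R_0t)\le\psi(t)$ for all $k$ and all $t\ge1$. For $t\le t_0$, this follows from the choice of $R_0$. For $t>t_0$, it follows by induction on $k$ from (7.3) with $\ell=\lfloor t^{1/4}\rfloor$. Taking the supremum over $k$ completes the proof. ∎

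**Lemma 7.4.** *If $\Psi$ decays faster than every power, then $\mathbf P(D_{1/2})=0$.*

*Proof.* By the Mecke formula and (2.2), the expected number of particles $A\in\mathcal L_{j-1}\cup\mathcal L_j$ of $\eta$ with $A\subset H_2$ and $X_j(A)>\kappa^{-j/2}$ is at most $C\kappa^{nj}\Psi(\kappa^{j/2})$. This is summable over $j\ge0$. So almost surely there is $j_0$ such that no such particle exists for $j\ge j_0$.

Consider a path in $H_2$ whose smallest layer index is $i\ge j_0$. Its particles in $\mathcal L_i$ are within distance $\kappa^{-i/2}$ of each other. For $j>i$, each of its particles in $\mathcal L_j$ is joined in $O_j$ to one of its particles in $\mathcal L_{j-1}$, and hence lies within distance $\kappa^{-j/2}$ of that particle. The diameter of the path is therefore at most $C\sum_{j\ge i}\kappa^{-j/2}$. This tends to zero as $i\to\infty$, so $D_{1/2}$ fails. ∎

The following lemma is needed only at $\gamma_u$.

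**Lemma 7.5.** *If $\xi>(d-2)/2$, then $\Psi$ decays faster than every power.*

*Proof.* We may assume that $A$ meets the axis $\{x=0\}$. Fix $i_0$ with $2^{i_0}\ge10\kappa^2$, and let $\mathcal S_i$ be the set of particles in $O_0$ that meet $\{|x|=2^i\}$. Let $B_k$ be the event that $A$ is joined in $O_0$ to a particle $K_{k+1}\in\mathcal L_0$ meeting $\{2^{k+1}\le|x|\le2^{k+2}\}$. On $B_k$, a path without repetitions from $A$ to $K_{k+1}$ passes, in this order, through distinct particles $K_i\in\mathcal S_i$, $i_0\le i\le k$.

Put $v_i:=(y(K_i)/2^i)^\xi$. By (2.1) and (2.4), we have $g(K_i,K_{i+1})\le Cv_iv_{i+1}$ and $g(A,K_{i_0})\le Cv_{i_0}$. With $\delta:=2\xi-(n-1)>0$, (2.2) gives
$$\int_{\mathcal S_i}v_i^2\,d\Lambda\le C\sum_{j\ge0}(2^i\kappa^j)^{n-1-2\xi}\le C2^{-\delta i}.$$
The possible particles $K_{k+1}$ have measure at most $C2^{nk}$. By the Mecke formula and the BK inequality, $\mathbf P(B_k)\le C^k2^{-\delta k^2/2}$. For large $R$, the event $X_0(A)>R$ implies $B_k$ for some $k\ge\log_2R-C$, and the claim follows. ∎

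*Proof of Theorem 3.1 (a).* For $\gamma<\gamma_u$, combine Lemmas 7.3, 7.4 and 5.3.

Now let $\gamma=\gamma_u$, where uniqueness fails by Theorem 3.2. If $\xi<1$, Proposition 6.3 shows that $\mathbf P(D_s)=0$ for some $s$. If $\xi>(d-2)/2$, the same follows from Lemmas 7.5 and 7.4. In both cases Lemma 5.3 gives (3.1). For $d=3$, these two cases cover all values of $\xi$. ∎

## 8 Proofs of the results for limit sets

*Proof of Theorem 4.1.* The statement for $\gamma>\gamma_u$ is contained in Proposition 6.3. From now on, assume (3.1). By dilation, a union bound and the Borel–Cantelli lemma, almost surely, for every $k\in\mathbb N$ and all sufficiently small $\varepsilon\in2^{-\mathbb N}$,
$$\text{all clusters in }\{y\le\varepsilon\}\text{ that meet }\{|x|\le k\}\text{ have diameter at most }\sqrt\varepsilon.\tag{8.1}$$

*Convergence of paths.* An infinite path without repetitions eventually leaves every bounded set. If it had two limit points, it would cross a fixed shell around a point of $\mathbb R^n$ infinitely often, at heights tending to zero. This contradicts (8.1) and proves (a).

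*Approach to limit points.* We claim that there is $r$ such that almost surely, for every $a\in\mathbb R^n$ and infinitely many $s\in8^{-\mathbb N}$,
$$\text{every path from }H(a,s/2)\text{ to }H(a,9s)^c\text{ meets }\mathbb B((a,s),r).\tag{8.2}$$

Call $(a',s)$ *bad* if the set $\{s<|z-(a',0)|<8s,\ y\le hs\}$ contains a path of diameter at least $s$. By (3.1), this has probability at most $Ch^{-n}e^{-c/h}$. Fix $h\in(0,1)$ such that this bound is less than $8^{-2n-1}$. For fixed $a'$, the events belonging to the scales $s=8^{-j}$ are independent.

By the Borel–Cantelli lemma, the following holds for all large $k$. For every $a'\in(8^{-2k}/\sqrt n)\mathbb Z^n$ with $|a'|\le k$, there is $s=8^{-j}$ with $k<j\le2k$ such that $(a',s)$ is not bad.

Given $a$, take such a pair with $|a-a'|\le s/2$. A path as in (8.2) has a subpath which crosses $\{3s\le|z-(a',0)|\le6s\}$ and all of whose particles meet this set. If the path avoided $H(a',8s)\cap\{y\ge hs/\kappa\}$, this subpath would make $(a',s)$ bad. This proves (8.2), with $r$ depending only on $h$ and $\kappa$.

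*Upper bound for the dimension.* Let $a$ be a limit point, with $|a|\le k$, of a cluster that meets $\mathbb B(\mathsf p,k)$. By (8.2), for infinitely many $j$ there is $x\in(8^{-j}/\sqrt n)\mathbb Z^n$ such that $|x-a|\le8^{-j}$ and $\mathbb B(\mathsf p,k)$ is joined to $\mathbb B((x,8^{-j}),r+1)$. By (2.4), the expected number of such $x$ with $|x|\le k+1$ is at most $C8^{(n-\xi)j}$. Hence these limit points form a set of $\sigma$-dimensional Hausdorff measure zero for every $\sigma>\max\{n-\xi,0\}$. If $\xi>n$, the set is empty, and by isotropy there are no unbounded clusters.

*Lower bound for the dimension.* This part does not use (3.1). Let $\xi<\alpha<n$ and $0<\sigma<n-\alpha$. With the notation of Section 5.1, put $p_m:=\mathbf P(I_m(x))$.

If $|x-x'|\ge C\theta^k$ for a suitable constant $C$, then the family of events $E_j(x')$, $j\ge k$, is independent of $I_m(x)$. By the Harris inequality, $p_m\ge\theta^{\alpha k}\,\mathbf P(\bigcap_{k\le j\le m}E_j(x'))$. Taking the least admissible $k\ge0$, we obtain
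$$\mathbf P(I_m(x)\cap I_m(x'))\le C|x-x'|^{-\alpha}p_m^2,\qquad x,x'\in[0,1]^n.$$
Consider the random measures $\nu_m(dx):=p_m^{-1}\mathbf 1_{I_m(x)}\,dx$ on $[0,1]^n$. Their total masses have mean one and bounded second moments. Their energies $\iint|x-x'|^{-\sigma}\nu_m(dx)\nu_m(dx')$ have bounded means. By the Paley–Zygmund and Markov inequalities, with positive probability a subsequence converges weakly to a nonzero measure of finite energy.

For a suitable $b$, this measure is carried by the limit sets of the finitely many clusters in $H_b$ that meet $[0,1]^n\times\{1\}$. By Frostman's energy criterion, one of these limit sets has dimension at least $\sigma$.

After a dilation, it follows that for some $r'\ge\sqrt n$ the following event has positive probability: some cluster in $H_1$ meets $\mathbb B(\mathsf p,r')$ and has a limit set of dimension at least $\sigma$. This event is increasing, so we may take it as both $L$ and $G$ in Lemma 5.2. Hence the limit set of every unbounded cluster has dimension at least $\sigma$. Letting $\sigma\uparrow n-\xi$ completes the proof of (b).

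*Total disconnectedness.* Let $\gamma<\gamma_1<\gamma_u$. Put $\eta_1:=\eta+\eta'$, where $\eta'$ is an independent Poisson process with intensity measure $(\gamma_1-\gamma)\Lambda$. Then (8.1) holds for $\eta_1$ as well.

Suppose that two clusters of $\eta$ in $\{y\le\varepsilon\}$ have a common limit point in $\mathbb R^n$. By (8.2), both meet infinitely many balls of radius $r$ whose heights tend to zero. Given $\eta$, almost surely one of these balls is covered by particles of $\eta'$ lying in $\{y\le\varepsilon\}$. There are only countably many pairs of clusters and values $\varepsilon\in2^{-\mathbb N}$. So almost surely any two such clusters belong to the same cluster of $\eta_1$ in $\{y\le\varepsilon\}$.

Now let $\mathcal C$ be a cluster of $\eta$, and let $Q\subset\partial_\infty\mathcal C\cap\{|x|<k\}$ be compact and connected. Take $\varepsilon\in2^{-\mathbb N}$ so small that (8.1) holds for $\eta_1$ and that $\mathcal C\not\subset\{y\le\varepsilon\}$. Every cluster of $\eta$ in $\{y\le\varepsilon\}$ that is contained in $\mathcal C$ then reaches height $\varepsilon/\kappa$. By (8.1) and local finiteness, only finitely many of these clusters meet $\{|x|\le k\}$.

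Their limit sets form a finite closed cover of $Q$. Since $Q$ is connected, those whose limit sets meet $Q$ lie in a single cluster of $\eta_1$ in $\{y\le\varepsilon\}$. Thus $\operatorname{diam}Q\le\sqrt\varepsilon$ for all small $\varepsilon$, and $Q$ is a point. Every nondegenerate continuum in the ideal boundary contains one that avoids $\infty$, so (c) follows. ∎

*Proof of Corollary 4.2.* Since $\xi$ is left-continuous and $0<\xi(\gamma_u)\le n/2$, we have $0<\xi<n$ on some interval $(\gamma_u-\varepsilon,\gamma_u]$. On this interval, the proof of the lower bound above produces unbounded clusters, while Theorem 3.2 excludes uniqueness. Hence there are infinitely many of them. The statement about the dimension follows from Theorem 4.1 (b) and the left-continuity of $\xi$. ∎
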